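\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\def\IR{\mathbb{R}}
\def\WW{\mathcal{W}}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\title{Rigidity and uniqueness of tangent flows for cylinders over Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chan, Chow, Ma, and Zhang \cite{CCMZ22} used the potential of the conjugate heat kernel to bound the scalar curvature of singularity models from below. We use the same function to control the Hessians of almost linear functions. For an arbitrary closed Einstein manifold $N$ of positive scalar curvature, we prove that if one tangent flow of a Ricci flow is $\IR^k\times N$, or a smooth finite quotient of it, then the tangent flow is unique. We also prove that $\IR^k\times N$ is isolated among shrinkers exactly when $N$ is. No stability or integrability assumption is made on $N$.
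\end{abstract}

\section{Introduction and background}

The first step in describing a singularity of the Ricci flow is to rescale around it. By Bamler's theory \cite{Bam20a,Bam20b,Bam20c}, a subsequence of the rescalings converges to a possibly singular shrinking soliton, called a tangent flow. Noncollapsed ancient solutions have tangent flows at infinity in the same way. A basic question is whether the limit depends on the subsequence. A related question is whether a given shrinker is isolated among all shrinkers.

For compact limits, uniqueness comes from the \L ojasiewicz--Simon inequality of Sun and Wang \cite{SW15}; see also Ache \cite{Ach12}. For asymptotically conical limits, see Li, Yan, and Zhang \cite{LYZ26}. The rigidity of round cylinders is due to Colding and Minicozzi \cite{CM21} and, for $\IR\times S^{n-1}$, to Li and Wang \cite{LW21}. Fang and Li \cite{FL25} proved a \L ojasiewicz inequality and strong uniqueness for cylindrical tangent flows.

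Li and Zhang \cite{LZ23} proved rigidity and uniqueness for the \emph{generalized cylinders} $\IR^k\times N$, where the Einstein manifold $N$ is $H$-stable and has an obstruction of order $3$. The first hypothesis restricts the spectrum of $N$, and the second implies that $N$ is isolated. As far as we know, hypotheses of both kinds appear in all earlier results on these cylinders for general Ricci flows. Without the first, unstable modes of $N$ can resonate with Hermite polynomials on $\IR^k$ and produce further infinitesimal deformations. Without the second, the cross-section might drift in its moduli space. In this paper we remove both.

Our starting point is the method of Chan, Chow, Ma, and Zhang \cite{CCMZ22}, which extends that of Chow, Lu, and Yang \cite{CLY11}. They treat the potential of a conjugate heat kernel like the potential of a shrinker, and use functions of it as barriers to spread an estimate from the center of the kernel to the rest of the manifold. We use the potential in this way, and also as a test function in the Bochner formula. The second use produces the second order obstruction directly, with no gauge fixing.

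A \emph{shrinker} $(M^n,g,f)$ is a complete connected manifold with $\Ric+\nabla^2f=\frac12g$. Integrals and $L^2$ norms are taken with respect to $d\nu=e^{-f}dg$ unless another measure is shown. We write
\[
\Delta_f=\Delta-\nabla_{\nabla f},\qquad (Lh)_{ij}=\Delta_fh_{ij}+2R_{ikjl}h_{kl},\qquad F=R+|\nabla f|^2-\tfrac n2 .
\]
On a shrinker $F-f$ is constant, $F$ is proper \cite{CZ10}, and $R\ge0$ \cite{Che09}. Moreover,
\begin{equation}\label{eq:F}
\Delta_fF=-F,\qquad |\nabla f|^2\le F+\tfrac n2 .
\end{equation}
Convergence of shrinkers means smooth pointed Cheeger--Gromov convergence of the metrics and of the functions $F$, based at minimum points of $F$. A shrinker is \emph{rigid} if every sequence converging to it is eventually isometric to it. Under a uniform entropy bound, pointed Gromov--Hausdorff convergence to a smooth shrinker is automatically smooth \cite{LLW21}.

We shall impose the following \emph{weighted positivity} condition on a shrinker $N$:
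\begin{equation}\tag{WP}\label{WP}
\int_N(F_N+d)\,|h|^2>0\quad\text{whenever } d\in\{1,2,\dots\},\ \ 0\ne h\in L^2,\ \ L_Nh=\tfrac d2h .
\end{equation}
Every closed Einstein manifold with $\Ric=\frac12g$ satisfies \eqref{WP}, because $F_N\equiv0$. More generally, \eqref{WP} holds if $F_N>-1$, and hence if $R_N>\frac12\dim N-1$.

The Ricci flows $(M^n,g_t)$ that we consider carry conjugate heat measures $d\nu_t=|t|^{-n/2}e^{-f_t}dg_t$ of mass one, and are of one of two types.
\begin{itemize}
\item[(FT)] $M$ is closed, $t\in[t_0,0)$, and $\nu_t$ is a limit of conjugate heat kernels based at points $(x_i,t_i)$ with $t_i\uparrow0$.
\item[(AN)] The flow is complete and defined for $t\le0$, its curvature is bounded on compact time intervals, and $\nu_t$ is a conjugate heat kernel based at time $0$ whose Nash entropy is bounded below.
\end{itemize}
For $s\in\IR$, the \emph{rescaled flow} is $(e^sg_{e^{-s}t},f_{e^{-s}t})$. Tangent flows are its subsequential $\mathbb F$-limits as $s\to s_*$, where $s_*=+\infty$ in case (FT) and $s_*=-\infty$ in case (AN). A smooth shrinker is the tangent flow along $s_i\to s_*$ precisely when the rescaled flows and their potentials converge smoothly to its self-similar flow; see \cite{Bam20b,Bam20c,Bam21,CMZ21}. We only work with this smooth convergence.

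\section{Statements of the results}

Our first result says that near a generalized cylinder the Euclidean factor cannot be bent. No curvature bound is assumed for the nearby shrinkers.

\begin{Theorem}\label{thm:split}
Let $N$ be a shrinker with bounded curvature that satisfies \eqref{WP}. If shrinkers $M_i$ converge to $\IR^k\times N$, then $M_i$ splits isometrically as $\IR^k\times N_i$ for all large $i$.
\end{Theorem}

This reduces the rigidity problem for the cylinder to that for its cross-section.

\begin{Corollary}\label{cor:rigid}
Let $N$ be as in Theorem \ref{thm:split}, for instance any closed Einstein manifold with $\Ric=\frac12g$. Then $\IR^k\times N$ is rigid if and only if $N$ is rigid.
\end{Corollary}

For example, $S^2\times S^2$ is rigid by Sun and Zhu \cite{SZ21}, so $\IR^k\times S^2\times S^2$ is rigid. This case is not covered by \cite{LZ23}: the difference of the metrics of the two factors is an unstable mode, and it resonates with the quadratic Hermite polynomials. When $N$ is a sphere, Section \ref{sec:split} gives a short new proof of the rigidity of round cylinders.

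Our main result allows $N$ to be non-rigid, and also allows quotients.

\begin{Theorem}\label{thm:unique}
Let $N$ be a closed shrinker satisfying \eqref{WP}, let $k\ge1$, and let $\bar M=(\IR^k\times N)/\Gamma$, where $\Gamma$ is a finite group acting freely and preserving the metric and the potential. Suppose that $\bar M$ is a tangent flow of a Ricci flow of type {\rm (FT)} or {\rm (AN)}. Then the rescaled flows converge smoothly to $\bar M$ along every sequence $s_i\to s_*$. In particular, the tangent flow is unique.
\end{Theorem}

\begin{Corollary}\label{cor:einstein}
Let $N$ be any closed Einstein manifold with $\Ric=\frac12g$. If a smooth finite quotient of $\IR^k\times N$ is a tangent flow at a singular point of a closed Ricci flow, then it is the only tangent flow at that point. The same holds at infinity for flows of type {\rm (AN)}.
\end{Corollary}

Thus $N$ may be any product of spheres, the Page metric, or a K\"ahler--Einstein cubic surface. In the last case $N$ moves in a moduli space, so uniqueness cannot be deduced from rigidity.

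The proof of Theorem \ref{thm:unique} alternates between improving estimates on a region and enlarging that region, and ends with a \L ojasiewicz inequality. This scheme comes from mean curvature flow \cite{CIM15,CM15}, and was adapted to Ricci flow, using pseudolocality, in \cite{CM21,LZ23,FL25}. The use of eigenfunctions of $\Delta_f$ as approximate coordinates is due to Colding and Minicozzi \cite{CM21}. The new ingredients are the second identity of Lemma \ref{lem:identity} and its combination with Lemma \ref{lem:positive}.

We remark that we make no claim about cross-sections that violate \eqref{WP}, and that Theorem \ref{thm:split} is not asserted for quotients.

\section{Proofs of the results}

\subsection{Proofs of Theorem \ref{thm:split} and Corollary \ref{cor:rigid}}\label{sec:split}

For any metric $g$ and function $f$, set $Z=\Ric+\nabla^2f-\frac12g$. If $\Delta_fu=-\lambda u$ and $T=\nabla^2u$, then the Bochner formula and the Ricci identities give
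\begin{align}
\tfrac12\Delta_fu^2&=|\nabla u|^2-\lambda u^2,\label{eq:B0}\\
\tfrac12\Delta_f|\nabla u|^2&=|T|^2-(\lambda-\tfrac12)|\nabla u|^2+Z(\nabla u,\nabla u),\label{eq:B1}\\
LT&=(1-\lambda)T+Z*T+\nabla Z*\nabla u.\label{eq:B2}
\end{align}

\begin{Lemma}\label{lem:identity}
On a shrinker, let $u\in W^{1,2}$ satisfy $\Delta_fu=-\lambda u$. Then the following integrals are finite, and
\begin{equation}\label{eq:identity}
\int|T|^2=\lambda(\lambda-\tfrac12)\int u^2,\qquad
\int F|T|^2=(\lambda-1)(\lambda-\tfrac12)\int Fu^2 .
\end{equation}
\end{Lemma}

\begin{proof}
For compactly supported $\phi$, \eqref{eq:F} gives
\[
\int F\phi^2=2\int\phi\langle\nabla\phi,\nabla f\rangle\le\frac12\int(F+\tfrac n2)\phi^2+2\int|\nabla\phi|^2 .
\]
By approximation,
\begin{equation}\label{eq:moment}
\int F\phi^2\le\frac n2\int\phi^2+4\int|\nabla\phi|^2\qquad\text{for all }\phi\in W^{1,2}.
\end{equation}
Let $\chi_r=\chi(F/r)$, where $\chi$ is nonincreasing, equals $1$ on $(-\infty,1]$, and vanishes on $[2,\infty)$. By \eqref{eq:F}, the functions $\Delta_f\chi_r$ and $\langle\nabla\chi_r,\nabla F\rangle$ are bounded uniformly in $r\ge1$ and are supported in $\{F\ge r\}$. Integrating \eqref{eq:B0} and \eqref{eq:B1} against $\chi_r$ and letting $r\to\infty$ gives the first identity.

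Now \eqref{eq:moment} shows that $Fu^2$ and $F|\nabla u|^2$ are integrable. So we may integrate the same two equations against $\chi_rF$ and let $r\to\infty$. Since $\Delta_fF=-F$, we obtain
\[
\int F|\nabla u|^2=(\lambda-\tfrac12)\int Fu^2,\qquad \int F|T|^2=(\lambda-1)\int F|\nabla u|^2 .\qedhere
\]
\end{proof}

For an almost linear $u$, the lemma forces the mean of $F$ with respect to $|T|^2d\nu$ to be about $-1$. The next lemma shows that this cannot happen on the cylinder.

\begin{Lemma}\label{lem:positive}
Let $N$ have bounded curvature and satisfy \eqref{WP}. If $0\ne h\in L^2$ solves $Lh=\frac12h$ on $\IR^k\times N$, then $\int(F+1)|h|^2>0$.
\end{Lemma}

\begin{proof}
Since the curvature is bounded, a cutoff argument shows that $L^2$ eigentensors of $L$ or $L_N$ lie in $W^{1,2}$. This justifies the integrations by parts below. Let $d\gamma=(4\pi)^{-k/2}e^{-|x|^2/4}dx$, and normalize the potential so that $\nu=\gamma\otimes\nu_N$. Expand $h=\sum_\alpha H_\alpha(x)h_\alpha$ in the orthonormal Hermite polynomials of $\gamma$, where $h_\alpha$ is a section of $S^2(\IR^k\oplus T^*N)$ over $N$. Then
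\[
L_Nh_\alpha=\tfrac12(1+|\alpha|)h_\alpha .
\]
On the blocks that involve $\IR^k$, the operator $L_N$ acts as $\Delta_f\le0$, so these blocks vanish. The sum is finite because $L_N$ is bounded above. Also $h_\alpha\perp h_\beta$ when $|\alpha|\ne|\beta|$.

We have $F=\frac14|x|^2-\frac k2+F_N$. The polynomial $x\cdot\nabla H_\alpha-|\alpha|H_\alpha$ has degree less than $|\alpha|$. Hence, when $|\alpha|=|\beta|$,
\[
\int\big(\tfrac14|x|^2-\tfrac k2\big)H_\alpha H_\beta\,d\gamma=\frac12\int x\cdot\nabla(H_\alpha H_\beta)\,d\gamma=|\alpha|\,\delta_{\alpha\beta}.
\]
It follows that
\[
\int(F+1)|h|^2=\sum_\alpha\int_N(F_N+1+|\alpha|)\,|h_\alpha|^2,
\]
and this is positive by \eqref{WP}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:split}]
Normalize the potentials by $f=F$. The spectrum $0=\lambda_0<\lambda_1\le\cdots$ of $-\Delta_f$ on a shrinker is discrete \cite{ChZ17}, and $\lambda_1\ge\frac12$ by \eqref{eq:identity}. Using cutoffs of $1,x_1,\dots,x_k$ as test functions, we see that $\lambda_k(M_i)\to\frac12$. If $\lambda_k(M_i)=\frac12$, then \eqref{eq:identity} provides $k$ linearly independent parallel gradient fields, and $M_i$ splits. So suppose that $\lambda^i:=\lambda_k(M_i)>\frac12$ along a subsequence. Let $u_i$ be a corresponding eigenfunction of unit $L^2$ norm.

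By \eqref{eq:moment}, no $L^2$ mass of $u_i$ escapes to infinity. Thus a subsequence converges locally smoothly to an eigenfunction $u\in W^{1,2}$ of unit norm with eigenvalue $\frac12$. Then $\nabla^2u=0$, so $\langle\nabla f,\nabla u\rangle=u/2$ and $\int Fu^2=\int\langle\nabla f,\nabla u^2\rangle=1$. Fatou's lemma, applied with the weight $F+\frac n2\ge0$, gives $\liminf\int Fu_i^2\ge1$.

By \eqref{eq:identity}, the tensors $h_i=\nabla^2u_i/\|\nabla^2u_i\|_{L^2}$ are well defined, and
\begin{equation}\label{eq:limsup}
\limsup_{i\to\infty}\int F|h_i|^2=\limsup_{i\to\infty}\frac{\lambda^i-1}{\lambda^i}\int Fu_i^2\le-1 .
\end{equation}
In particular, no $L^2$ mass of $h_i$ escapes to infinity either. By \eqref{eq:B2} and interior estimates, a subsequence converges to a tensor $h$ of unit norm with $Lh=\frac12h$. Fatou's lemma gives $\int F|h|^2\le-1$, contradicting Lemma \ref{lem:positive}.
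\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rigid}]
The maximal Euclidean factor of a complete manifold is determined by the functions with vanishing Hessian. Hence $\IR^k\times N'\cong\IR^k\times N$ implies $N'\cong N$. So if $\IR^k\times N$ is rigid, then $N$ is rigid. Conversely, if $M_i\to\IR^k\times N$, then $M_i=\IR^k\times N_i$ for large $i$ by Theorem \ref{thm:split}, and $N_i\to N$ by the same cancellation.
\end{proof}

\subsection{Almost splitting on a large region}

From now on we are in the setting of Theorem \ref{thm:unique}. We write $(g,f)$ for the time $-1$ slice of the rescaled flow with parameter $s$. The model $(\bar M,\bar g,\bar f)$ is normalized to have mass one. Put
\[
w=2\Delta f-|\nabla f|^2+R+f,\qquad q=R+|\nabla f|^2-f,\qquad \WW=\int(R+|\nabla f|^2+f)=\int w .
\]
The definitions and the Bianchi identity give
\begin{equation}\label{eq:bianchi}
\nabla w=2\Div_fZ,\qquad q=2\tr Z+n-w,\qquad \Delta_ff+f=\tr Z+\tfrac n2-q,
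\end{equation}
where $\Div_fZ=\Div Z-Z(\nabla f,\cdot)$. We use the following known facts, in which $C$ does not depend on $s$. For their validity in case (AN), see also \cite{CTY11,Bam21,CMZ21}.
\begin{itemize}
\item[(a)] $f\ge-C$ \cite[Theorem 7.1]{Bam20a}, and $R\ge-C$ by the maximum principle or \cite{Che09}.
\item[(b)] $w\le C$. This is Perelman's differential Harnack estimate \cite[\S9]{Per02}.
\item[(c)] $\WW(s)$ is bounded, and $\WW'(s)=2\int|Z|^2$ \cite[\S3]{Per02}.
\item[(d)] $\int\phi^2-(\int\phi)^2\le2\int|\nabla\phi|^2$ for compactly supported $\phi$ \cite{HN14}.
\item[(e)] For each $K$ there is $r\in(0,\frac12)$ with the following property. If $|{\Rm}|\le K$ on $B_g(x,1)$ and this ball has volume at least $1/K$, then the rescaled flow satisfies $|{\Rm}|\le r^{-2}$ on $B_g(x,r)\times[-1,-1+r^2]$ \cite[\S10]{Per02}, \cite{CTY11,Lu10}.
\end{itemize}

Call $(x,s)$ \emph{$r$-controlled} if the injectivity radius of $g$ at $x$ is at least $r$ and the rescaled flow has $|{\Rm}|\le r^{-2}$ on $B_g(x,r)\times[-1-r^2,-1+r^2]$.

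We fix three constants that depend only on the model. First choose $K$ so that $\IR^k\times N$ has $|{\Rm}|\le K/2$ and its unit balls have volume at least $2|\Gamma|/K$. By (e) and the Cheeger--Gromov--Taylor estimate, there are $\eta\le\frac1{10}$ with $1/\eta\in\mathbb N$, and $r_0>0$, such that the hypothesis of (e) at $(x,s)$ makes $(x,s+\eta)$ $r_0$-controlled. We decrease $r_0$ so that all points of the model are $2r_0$-controlled.

\begin{Definition}
The time $s$ is \emph{$\delta$-close} if there is an embedding $\iota:\{\bar f\le1/\delta\}\to M$ such that $(\iota^*g,\iota^*f)$ is within $\delta$ of $(\bar g,\bar f)$ in $C^{\lfloor1/\delta\rfloor}$. Let $p$ be the image of a fixed minimum point of $\bar f$, and let $\Omega_a$ be the component of $\{f\le a\}$ that contains $p$.

For $\Lambda\ge2/\delta$, the time $s$ is \emph{$(\delta,\Lambda)$-regular} if it is $\delta$-close, all points of $\Omega_\Lambda$ are $r_0$-controlled, and
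\begin{equation}\label{eq:drop}
\WW(s+1)-\WW(s-1)\le b^2,\qquad\text{where } b:=e^{-3\Lambda/4}.
\end{equation}
\end{Definition}

Until the proof of Theorem \ref{thm:unique}, we assume that $s$ is $(\delta,\Lambda)$-regular with $\delta$ sufficiently small. Constants do not depend on $s$, $\delta$, or $\Lambda$, but may depend on the number of derivatives taken. We write $X\lesssim Y$ if for every $\epsilon>0$ we have $X\le C_\epsilon e^{\epsilon\Lambda}Y$. In particular, this notation absorbs powers of $\Lambda$. Let $\rho=1+|f|$.

\begin{Lemma}\label{lem:local}
Suppose that $|s'-s|\le\frac12$, that $(x,s')$ is $r$-controlled, and that $f\le\frac54\Lambda$ at $(x,s')$. Then at this point, for all $j$ and with constants depending also on $r$,
\[
|\nabla^j{\Rm}|\le C,\qquad |\nabla^{j+1}f|\le C\rho^{j+1},\qquad |\nabla^jZ|\lesssim be^{f/2}.
\]
\end{Lemma}

\begin{proof}
The first bound is Shi's estimate. By (a), the conjugate heat solution $v=|t|^{-n/2}e^{-f}$ is bounded above near $t=-1$ by a constant $A$. On a smaller parabolic neighborhood, the local gradient estimate $|\nabla\log v|\le C(1+\log(A/v))$ of \cite[Theorem 10]{EKNT08} gives $|\nabla f|\le C\rho$. After a parabolic rescaling by $\rho(x)$, the gradient of $f$ is bounded. Interior estimates for the equation
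\begin{equation}\label{eq:ft}
\partial_tf=-\Delta f+|\nabla f|^2-R+\frac n{2|t|}
\end{equation}
then bound all space-time derivatives of $f$ at that scale.

On a parabolic neighborhood of radius $c/\rho(x)$, the oscillation of $f$ is at most $1$. By (c) and \eqref{eq:drop}, the unweighted space-time $L^2$ norm of $Z$ there is at most $Cbe^{f(x)/2}$. Interpolating with the higher derivative bounds gives $|\nabla^jZ|\le C_\epsilon\rho^C(be^{f/2})^{1-\epsilon}$ for every small $\epsilon>0$.
\end{proof}

\begin{Lemma}\label{lem:shape}
The set $\Omega_\Lambda$ is compact and deformation retracts onto $\Omega_{a_0}$, for a fixed large $a_0$. Each $x\in\Omega_\Lambda$ is joined to $p$ by a path of length at most $C\sqrt\Lambda$ on which $f\le\max\{f(x),a_0\}$. For $a_0\le a\le\Lambda$, the volume of $\Omega_a$ is at most $Ca^C$. Finally, $F:=f-(\Delta_ff+f)(p)$ satisfies
\begin{equation}\label{eq:almostF}
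|\Delta_fF+F|+|w-w(p)|\lesssim be^{f/2},\qquad \big||\nabla f|^2-F\big|\le C\qquad\text{on }\Omega_\Lambda .
\end{equation}
\end{Lemma}

\begin{proof}
By \eqref{eq:bianchi} and Lemma \ref{lem:local}, we have $|\nabla q|+|\nabla w|\lesssim be^{f/2}\le e^{-\Lambda/4}$ on $\Omega_\Lambda$. Choose $a_0$ large in terms of the model and $r_0$. Then $\Omega_{a_0}$ is a small perturbation of the connected set $\iota(\{\bar f\le a_0\})$.

Flow $\partial\Omega_{a_0}$ by $\nabla f/|\nabla f|^2$. As long as $f\le\Lambda$ and $|\nabla f|^2\ge f/2$, a trajectory has length at most $C\sqrt\Lambda$. Along it we therefore have $|q-q(p)|\le1$, so $|\nabla f|^2=f+O(1)>f/2$. Thus all trajectories reach the level $\Lambda$. Their union with $\Omega_{a_0}$ is compact and is open in $\{f\le\Lambda\}$, so it equals $\Omega_\Lambda$.

This proves the first two assertions. Integrating along the paths and using \eqref{eq:bianchi} gives \eqref{eq:almostF}. Since $|\nabla^2f|\le C$, we have $\Div(\nabla f/|\nabla f|^2)=O(1/f)$, which gives the volume bound.
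\end{proof}

By the lemma, the covering $\IR^k\times N\to\bar M$ induces a $|\Gamma|$-sheeted covering of $\Omega_\Lambda$. In Propositions \ref{prop:hess}--\ref{prop:loj} we work on this covering and add $\log|\Gamma|$ to $f$ and $\bar f$. This preserves weighted volumes and shifts both entropies by the same constant, so we suppress it in the notation.

\begin{Proposition}\label{prop:hess}
There are functions $u_1,\dots,u_k$ on $\Omega_\Lambda$ with $\Delta_fu_a=-\lambda_au_a$, such that $|\lambda_a-\frac12|\lesssim b$ and
\begin{equation}\label{eq:hess}
|\nabla^{j+2}u_a|\lesssim b^{1/2}+e^{(f-\Lambda)/2}\qquad\text{on }\Omega_{\Lambda-2},\text{ for all }j\ge0 .
\end{equation}
As $\delta\to0$, they subconverge locally smoothly to orthonormal linear coordinates on $\IR^k$.
\end{Proposition}

\begin{proof}
\emph{Step 1: the eigenfunctions.} Let $u_0,\dots,u_k$ be the first $k+1$ Dirichlet eigenfunctions of $-\Delta_f$ on $\Omega_\Lambda$, chosen orthogonal with $\int u_a^2=2$. Test functions from the model show that $\lambda_0=o(1)$ and $\lambda_k\le\frac12+o(1)$ as $\delta\to0$.

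By \eqref{eq:almostF}, we have $F>0$ and $(\Delta_f+\lambda_a)F<0$ outside $\Omega_{a_0}$. Interior estimates bound $u_a$ on $\Omega_{a_0}$, so the maximum principle for $u_a/F$ gives $|u_a|\le C\rho$. Schauder estimates on balls of radius $c/\rho$ then give
\begin{equation}\label{eq:poly}
|\nabla^ju_a|\le C\rho^{C}\qquad\text{on }\Omega_{\Lambda-1}.
\end{equation}
By the volume bound, no $L^2$ mass is lost as $\delta\to0$. The limits are thus $k+1$ orthogonal eigenfunctions on $\IR^k\times N$ with eigenvalues at most $\frac12$. Since $N$ is closed, \eqref{eq:identity} gives $\lambda_1(N)>\frac12$. Hence $u_0$ tends to a constant, and $u_1,\dots,u_k$ tend to orthonormal linear coordinates.

\emph{Step 2: the integral estimate.} Let $u=u_a$ and $\lambda=\lambda_a$ with $a\ge1$, and let $T=\nabla^2u$. Put
\[
\mathcal E=b+\sup_{\Omega_\Lambda}e^{-f/2}\big(|Z|+|\nabla Z|+|\Delta_fF+F|\big),
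\]
so that $\mathcal E\lesssim b$. Let $\chi$ be a cutoff function of $f$ that equals $1$ on $\Omega_{\Lambda-2}$ and vanishes outside $\Omega_{\Lambda-1}$. We integrate \eqref{eq:B0} and \eqref{eq:B1} against $\chi$ and $\chi F$, as in Lemma \ref{lem:identity}. By \eqref{eq:poly} and the volume bound, the terms containing $Z$ or $\Delta_fF+F$ are $O(\mathcal E)$. The terms containing derivatives of $\chi$ are $O(\Lambda^Ce^{-\Lambda})=O(b)$. Hence
\begin{equation}\label{eq:approx}
\begin{split}
\int\chi|T|^2&=\lambda(\lambda-\tfrac12)\int\chi u^2+O(\mathcal E),\\
\int\chi F|T|^2&=(\lambda-1)(\lambda-\tfrac12)\int\chi Fu^2+O(\mathcal E).
\end{split}
\end{equation}

We claim that $\int\chi|T|^2\le C\mathcal E$ when $\delta$ is small. Otherwise there is a sequence of examples with $\delta\to0$ and $\mathcal E=o(\int\chi|T|^2)$. By Step 1, $\lambda\to\frac12$, and both $\int\chi u^2$ and $\int\chi Fu^2$ tend to $2$. So $h=T/(\int\chi|T|^2)^{1/2}$ satisfies $\int\chi F|h|^2\to-1$. By \eqref{eq:B2}, we have $Lh-(1-\lambda)h=O(\mathcal E^{1/2})\to0$ on compact sets. As after \eqref{eq:limsup}, a subsequence converges to a tensor of unit norm that contradicts Lemma \ref{lem:positive}. This proves the claim, and \eqref{eq:approx} then gives $|\lambda-\frac12|\lesssim b$.

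\emph{Step 3: the barrier.} By \eqref{eq:B2} and \eqref{eq:poly}, there is a constant $A$ such that
\[
(\Delta_f+A)|T|\ge-S,\qquad 0\le S\lesssim be^{f/2}\le e^{(f-\Lambda)/2},
\]
at the points of $\Omega_{\Lambda-1}$ where $T\ne0$. By \eqref{eq:almostF},
\[
(\Delta_f+A)F^{A+1}=\big(-1+O(F^{-1})\big)F^{A+1},\qquad (\Delta_f+A)e^{f/2}=\big(-\tfrac14F+O(1)\big)e^{f/2}.
\]
Thus, outside $\Omega_{a_1}$ for a fixed $a_1$, the positive function $B=b^{1/2}F^{A+1}+e^{(f-\Lambda)/2}$ satisfies $(\Delta_f+A)B\le-e^{(f-\Lambda)/2}$.

On $\Omega_{a_1}$ we have $|T|\lesssim b^{1/2}$, by Step 2 and interior estimates for \eqref{eq:B2}. On $\partial\Omega_{\Lambda-1}$ we have $|T|\lesssim1\lesssim B$, by \eqref{eq:poly}. If $|T|/B$ attains a positive maximum $m$ between these two hypersurfaces, then $me^{(f-\Lambda)/2}\le S$ at that point, so $m\lesssim1$. This proves \eqref{eq:hess} for $j=0$. Schauder estimates for \eqref{eq:B2} on balls of radius $c/\Lambda$ give the general case.
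\end{proof}

Set
\[
\Lambda'=(1-\tfrac\eta4)\Lambda,\qquad D=\{\tfrac14|x|^2\le\Lambda'\}\subset\IR^k,\qquad \psi(x)=b^{1/2}+e^{|x|^2/8-\Lambda/2}\,\mathbf 1_D(x).
\]
Then
\begin{equation}\label{eq:psi}
\sup\psi\le2b^{\eta/6},\qquad \int(1+|x|)^C\psi^2\,d\gamma\lesssim b,\qquad e^{-\Lambda'}\le b^{7/6}.
\end{equation}

\begin{Proposition}\label{prop:chart}
There are an embedding $\Psi:D\times N\to\Omega_{\Lambda-2}$, whose image contains $\Omega_{\Lambda'-C}$, and a pair $(g^0,f^0)$ on $N$, such that for all $j\ge0$,
\[
\big|\nabla^j(\Psi^*g-dx^2-g^0)\big|+\big|\nabla^j(\Psi^*f-\tfrac14|x|^2-f^0)\big|\lesssim\psi .
\]
As $\delta\to0$, the pair $(g^0,f^0)$ tends smoothly to the restriction of $(\bar g,\bar f)$ to $\{0\}\times N$.
\end{Proposition}

\begin{proof}
Multiply $u=(u_1,\dots,u_k)$ by a constant matrix close to the identity, so that the gradients are orthonormal at a point over $p$. We work on $\Omega_{\Lambda'+C}$, where the right side of \eqref{eq:hess} is at most $Cb^{\eta/6}$. Integrate \eqref{eq:hess} along the paths of Lemma \ref{lem:shape}, and use $\langle\nabla f,\nabla u_a\rangle=\Delta u_a-\Delta_fu_a$. This shows that
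\[
\langle\nabla u_a,\nabla u_c\rangle-\delta_{ac}\qquad\text{and}\qquad\langle\nabla f,\nabla u_a\rangle-\tfrac12u_a,
\]
together with their derivatives, obey the bound in \eqref{eq:hess}. Let $X_a$ be the vector fields in the span of the gradients with $X_au_c=\delta_{ac}$. Then $\nabla X_a$ and $X_af-\frac12u_a$ obey the same bounds.

By Proposition \ref{prop:hess}, one component of $\{u=0\}$ is a small graph over $\{0\}\times N$. Identify it with $N$, and let $(g^0,f^0)$ be the restriction of $(g,f)$ to it. Define $\Psi(x,y)$ by flowing $y\in N$ for unit time along $\sum x_aX_a$. At time $\sigma$ on this curve we have $u=\sigma x$ and
\[
\big|f-f^0(y)-\tfrac14\sigma^2|x|^2\big|\lesssim\psi(x).
\]
So the curve stays in $\Omega_{\Lambda'+C}$, and $\Psi$ is well defined. It is injective because $u\circ\Psi=x$.

The covariant derivatives of $\sum x_aX_a$ along the curve are $\lesssim\psi(x)$. The variational equations and Gronwall's inequality therefore give the stated estimates. Finally, $f>\Lambda'-C$ on the boundary of the image. Hence the image contains the connected set $\Omega_{\Lambda'-C}$.
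\end{proof}

\subsection{A \L ojasiewicz inequality}

We regard $\WW$ as a function of a metric and a probability measure. Its first variation is
\begin{equation}\label{eq:variation}
D\WW(\dot g,\dot\nu)=-\int\langle Z,\dot g\rangle\,d\nu+\int(w-c)\,d\dot\nu
\end{equation}
for any constant $c$.

We recall the result of Sun and Wang \cite{SW15} for a closed shrinker $(N,g_N,\nu_N)$. For $g'$ close to $g_N$ in $C^l$, with $l$ large, the minimizer $\nu_{g'}$ of $\WW(g',\cdot)$ is unique and depends analytically on $g'$. Moreover, for some $\theta_0\in(0,1]$,
\[
|\WW(g',\nu_{g'})-\WW(g_N,\nu_N)|\le C\|Z(g',\nu_{g'})\|_{L^2}^{1+\theta_0}.
\]
It follows that every pair $(g',\nu')$ close to $(g_N,\nu_N)$ in $C^l$, with associated quantities $Z'$ and $w'$, satisfies
\begin{equation}\label{eq:SW}
|\WW(g',\nu')-\WW(g_N,\nu_N)|\le C\Big(\|Z'\|_{L^2}+\inf_c\|w'-c\|_{L^2}\Big)^{1+\theta_0}.
\end{equation}
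Indeed, let $\phi$ be the difference of the potentials of $\nu'$ and $\nu_{g'}$. Then $w'$ equals $(2\Delta_f+1)\phi-|\nabla\phi|^2$ up to a constant, and the mean of $\phi$ is quadratically small. Since $\lambda_1(N)>\frac12$, we get $\|\phi\|_{W^{2,2}}\le C\inf_c\|w'-c\|_{L^2}$. Replacing $\nu'$ by $\nu_{g'}$ changes $Z'$ by $\nabla^2\phi$ and changes $\WW$ by $O(\|\phi\|_{W^{1,2}}^2)$.

Let $\mu$ be the value of $\WW$ on the model.

\begin{Proposition}\label{prop:loj}
There is $\theta\in(0,1)$, depending only on the model, such that $|\WW(s)-\mu|\le Cb^{1+\theta}$.
\end{Proposition}

\begin{proof}
\emph{Step 1: truncation.} In the region $\Lambda'-1\le\frac14|x|^2\le\Lambda'$, interpolate between $\Psi^*(g,f)$ and $(dx^2+g^0,\frac14|x|^2+f^0)$. Extend by the latter pair to all of $\IR^k\times N$.

Let $\chi$ be a cutoff function of $f$ that equals $1$ on $\Omega_{\Lambda'-C-1}$ and vanishes outside $\Omega_{\Lambda'-C}$. It descends to $M$. By (d) and the volume bound, $\int_M(1-\chi)\lesssim e^{-\Lambda'}$. By (a) and (b),
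\[
\int\chi(R+|\nabla f|^2+f)-C\int_M(1-\chi)\le\WW(s)\le\int\chi w+C\int_M(1-\chi).
\]
The two main terms differ by $2\int\langle\nabla\chi,\nabla f\rangle$, which is also $\lesssim e^{-\Lambda'}$ in absolute value. Hence we can normalize the extended pair to have mass one by adding a constant of size $\lesssim b^{7/6}$ to its potential. The resulting pair $\tilde P=(\tilde g,\tilde\nu)$ satisfies
\begin{equation}\label{eq:trunc}
|\WW(s)-\WW(\tilde P)|\lesssim b^{7/6}.
\end{equation}
For a suitable constant $c$, put $e(x)=\sup_{\{x\}\times N}(|\tilde Z|+|\tilde w-c|)$. Lemmas \ref{lem:local} and \ref{lem:shape} give $e(x)\lesssim b\exp(|x|^2/8)$ where $\frac14|x|^2\le\Lambda'-1$. Elsewhere $e(x)\le C(1+|x|)^2$. Therefore
\begin{equation}\label{eq:gradient}
\int e(x)\,d\gamma\lesssim b .
\end{equation}

\emph{Step 2: averaging.} Let $g'=\int\tilde g|_{\{x\}\times N}\,d\gamma(x)$, and let $\nu'$ be the push-forward of $\tilde\nu$ to $N$. Set
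\[
P=(dx^2+g',\gamma\otimes\nu'),\qquad \xi=\tilde P-P .
\]
We measure variations of the measure by their densities with respect to $\gamma\otimes\nu'$. By Proposition \ref{prop:chart} and \eqref{eq:psi}, $\xi$ and its derivatives are $\lesssim\psi$. Also $(g',\nu')$ is close to $(g_N,\nu_N)$ in $C^l$.

The $TN\otimes TN$ block of $\xi$ and the density component of $\xi$ have $\gamma$-mean zero at each point of $N$. For any product pair $Q=(dx^2+g'',\gamma\otimes\nu'')$, the quantities $Z$ and $w$ are pulled back from $N$. So \eqref{eq:variation} gives
\begin{equation}\label{eq:orth}
D\WW_Q(\xi)=0\qquad\text{for every such }Q .
\end{equation}
Let $\varphi(\sigma)=\WW(P+\sigma\xi)$. Then $\varphi'(0)=0$, and $|\varphi'(1)|\lesssim b\sup\psi$ by \eqref{eq:gradient}. On $[0,1]$ we have
\[
|\varphi'''|\lesssim\int(1+|x|)^C\psi^3\,d\gamma\lesssim b\sup\psi .
\]
The trapezoid rule for $\int_0^1\varphi'$ and \eqref{eq:psi} now give
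\begin{equation}\label{eq:avg}
|\WW(\tilde P)-\WW(P)|\lesssim b^{1+\eta/6}.
\end{equation}

\emph{Step 3: the cross-section.} Let $\omega$ be a smooth mass-preserving variation of $(g',\nu')$ of unit $L^2$ norm, regarded as a variation of $P$ through product pairs. Put $\beta(\sigma)=D\WW_{P+\sigma\xi}(\omega)$. Differentiating \eqref{eq:orth} in the direction $\omega$ gives $\beta'(0)=0$.

Formula \eqref{eq:variation} contains no derivatives of $\omega$, and our bounds for $\xi$ are uniform along $N$. Hence $|\beta(1)|\lesssim b$ by \eqref{eq:gradient}, and
\[
|\beta''|\lesssim\int(1+|x|)^C\psi^2\,d\gamma\lesssim b .
\]
So $|\beta(0)|\lesssim b$. As $\omega$ is arbitrary, $\|Z'\|_{L^2}+\inf_c\|w'-c\|_{L^2}\lesssim b$. Since $\WW$ is additive on products, \eqref{eq:SW} gives $|\WW(P)-\mu|\lesssim b^{1+\theta_0}$. Together with \eqref{eq:trunc} and \eqref{eq:avg}, this proves the proposition for any $\theta<\min\{\theta_0,\eta/6\}$.
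\end{proof}

\subsection{Proofs of Theorem \ref{thm:unique} and Corollary \ref{cor:einstein}}

We transport the embedding $\iota$ forward in time by $\partial_t\iota=-\nabla^{g_t}f_t\circ\iota$. Then
\begin{equation}\label{eq:modified}
\partial_s(\iota^*g)=-2\iota^*Z,\qquad\partial_s(\iota^*f)=-\iota^*\tr Z .
\end{equation}
At later times, $p$ and $\Omega_a$ are defined using the transported embedding. The next lemma shows that the controlled region grows.

\begin{Lemma}\label{lem:extend}
At time $s+\eta$, all points of $\Omega_{\Lambda+1}$ are $r_0$-controlled. During $[s,s+\eta]$, we have $|\nabla^jZ|\le C(j,\delta)\,b^{1-\theta/2}$ on the image of $\iota$.
\end{Lemma}

\begin{proof}
Let $U\subset M$ be the set $\Omega_{(1-\eta/2)\Lambda}$ at time $s$. By Proposition \ref{prop:chart}, the hypothesis of (e) holds at each $x\in U$. Thus $(x,s+\eta)$ is $r_0$-controlled. Since $(x,s)$ is also $r_0$-controlled, there is a fixed $r_1>0$ such that $(x,s')$ is $r_1$-controlled for all $s'\in[s,s+\eta]$. In particular, the intrinsic diameter of $U$ stays below $C\sqrt\Lambda$.

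Consider the maximal subinterval $[s,s'']$ on which $f\le\frac54\Lambda$ in $U$ and the image of $\iota$ stays in $U$. On it, Lemma \ref{lem:local} and \eqref{eq:bianchi} give $|Z|+|\nabla q|\lesssim e^{-\Lambda/8}$ in $U$. By \eqref{eq:modified}, $\iota^*f$ changes by at most $1$. So $f(p)$ stays bounded, and so does $q(p)$, by Lemma \ref{lem:local}. Hence $|q|\le C$ on $U$.

In the time variable $t\in[-1,-e^{-\eta}]$ of the rescaled flow, equation \eqref{eq:ft} reads
\[
\partial_t(|t|f)=q-R-\tr Z,
\]
where the right side is computed in the normalized metric. It follows that
\[
\big|f(x,s')-e^{s'-s}f(x,s)\big|\le C\qquad\text{for }x\in U,\ s'\in[s,s''].
\]
Thus $f\le e^\eta\Lambda+C<\frac54\Lambda$ on $U$. On $\partial U$ we have $f\ge(1-\frac\eta2)\Lambda-C$, and this exceeds $\sup\iota^*f$ because $\Lambda\ge2/\delta$. Therefore $s''=s+\eta$.

At that time, $f\ge e^\eta(1-\frac\eta2)\Lambda-C>\Lambda+1$ on $\partial U$, so $\Omega_{\Lambda+1}\subset U$. This is the first assertion. The second follows from Lemma \ref{lem:local}.
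\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
By (c), $\WW(s)$ has a finite limit as $s\to s_*$. Consider the sequence of times along which the rescaled flows converge to $\bar M$. For fixed $\delta$ and $\Lambda\ge2/\delta$, all but finitely many of these times are $(\delta,\Lambda)$-regular. By Proposition \ref{prop:loj}, the limit of $\WW$ is therefore $\mu$. Put $E=\WW-\mu$.

Fix a small $\delta>0$, and let $\epsilon>0$ be much smaller. Let $I$ be a half-line ending at $s_*$ such that $|E|\le\epsilon^2/2$ within distance $2$ of $I$. Let $s_0\in I$ be any time that is $(\delta/2,\Lambda_0)$-regular with $b_0=e^{-3\Lambda_0/4}\le\epsilon$. Such times exist arbitrarily close to $s_*$.\medskip

\noindent\textbf{Claim.} \emph{If $\epsilon\le\bar\epsilon(\delta)$, then every $s\in I$ with $s\ge s_0$ is $\delta$-close, by means of the transported embedding.}

\begin{proof}[Proof of the claim]
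Let $\kappa=e^{-3/4}$, and define
\[
s_j=s_0+j\eta,\qquad\zeta_j^2=E(s_j+1)-E(s_j-1),\qquad b_{j+1}=\max\{\kappa b_j,\zeta_{j+1}\}.
\]
Write $b_j=e^{-3\Lambda_j/4}$. Then $\Lambda_{j+1}\le\Lambda_j+1$, and $\zeta_j\le b_j\le\epsilon$ as long as $s_j$ is within distance $1$ of $I$.

Suppose that $s_0,\dots,s_J\in I$ are $\delta$-close. By induction, Lemma \ref{lem:extend} shows that $s_j$ is $(\delta,\Lambda_j)$-regular for $j\le J$. So $|E(s_j)|\le Cb_j^{1+\theta}$ by Proposition \ref{prop:loj}. With $m=1/\eta$, set
\[
G_j=\sum_{i=1-m}^mE(s_j+i\eta)-b_j^2 .
\]
Since $E$ is monotone, each summand differs from $E(s_j)$ by at most $\zeta_j^2$. Hence, for $j\le J$,
\[
|G_j|\le Cb_j^{1+\theta},\qquad G_{j+1}-G_j=\zeta_{j+1}^2-b_{j+1}^2+b_j^2\ge(1-\kappa^2)b_j^2 .
\]
Let $\alpha=\theta/(2+2\theta)$ and $\Phi(G)=\operatorname{sgn}(G)|G|^\alpha$. The function $\Phi$ is increasing, and $\Phi'\ge cb_j^{-1-\theta/2}$ on $[G_j,G_j+(1-\kappa^2)b_j^2]$. Thus $\Phi(G_{j+1})-\Phi(G_j)\ge cb_j^{1-\theta/2}$. As $|G_0|+|G_{J+1}|\le C\epsilon^2$, summation gives
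\[
\sum_{j=0}^Jb_j^{1-\theta/2}\le C\epsilon^{2\alpha}.
\]
By \eqref{eq:modified} and Lemma \ref{lem:extend}, for as long as $(\iota^*g,\iota^*f)$ remains $\delta$-close to the model during $[s_0,s_{J+1}]$, it moves by at most $C(\delta)\epsilon^{2\alpha}$ in $C^{\lfloor1/\delta\rfloor}(\{\bar f\le1/\delta\})$. This bound does not depend on $J$, and it is less than $\delta/4$ for small $\epsilon$. The claim follows by continuity and induction on $J$.
\end{proof}

In case (FT), the claim covers all sufficiently large $s$. In case (AN), we may let $s_0\to-\infty$ with $I$ fixed, so it covers every compact subinterval of $I$. Now take any sequence of times tending to $s_*$. Since $\delta$ is arbitrary, there are embeddings, transported by $-\nabla f$, for which $(\iota^*g,\iota^*f)$ converges smoothly to $(\bar g,\bar f)$ on longer and longer intervals centered at these times. Undoing the transport and the normalization, we conclude that the rescaled flows and their potentials converge smoothly to the self-similar flow of $\bar M$.
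\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:einstein}]
Here $F_N\equiv0$, so \eqref{WP} holds and Theorem \ref{thm:unique} applies.
\end{proof}

\end{document}
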